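\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{enumerate}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BE}{\mathbb{E}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ls}{\llbracket}
\newcommand{\rs}{\rrbracket}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
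\newcommand{\lam}{\lambda}

\title{On complexes of bounded degree with near-Ramanujan links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k\geq 3$ there are arbitrarily large $k$-regular graphs whose non-trivial eigenvalues are at most $2\sqrt{k-1}+\eps$ in absolute value. We prove the analogous statement for two-sided local spectral expanders of bounded degree. For all $d\geq 2$, $k\geq 3$ and $\eps>0$ we construct infinitely many $d$-dimensional simplicial complexes with uniformly bounded vertex degrees, in which every $(d-1)$-cell lies in exactly $k$ cells of dimension $d$ and every link has two-sided expansion at most $(2\sqrt{k-1}+\eps)/k$. It follows that the least $k$ for which two-sided $\lam$-expanders of bounded degree exist has order $\lam^{-2}$ in every dimension. The complexes come from a degree reduction theorem, which lowers the degree of the $(d-1)$-cells of any sufficiently good regular expander to $k$ and multiplies its size by a constant.
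\end{abstract}

\section{Introduction}

The relation between the degree of a regular graph and its spectral expansion is well understood. By the Alon--Boppana bound \cite{Nil91}, a $k$-regular graph on $n$ vertices has a non-trivial eigenvalue which is at least $2\sqrt{k-1}-o_n(1)$. This bound is asymptotically attained in every degree, and at both ends of the spectrum at once:

\begin{theorem}[Friedman \cite{Fri08}]\label{thm:friedman}
For every $k\geq 3$ and $\eps>0$ there are infinitely many $k$-regular graphs all of whose non-trivial eigenvalues have absolute value at most $2\sqrt{k-1}+\eps$.
\end{theorem}

The goal of this paper is to prove a version of Theorem \ref{thm:friedman} for simplicial complexes of bounded degree and arbitrary dimension.

We first fix some terminology. A \emph{$d$-complex} is a finite pure simplicial complex $X$ of dimension $d$, and $X^j$ is its set of $j$-cells. The \emph{codimension} of a cell $\rho$ is $d+1-|\rho|$, so the empty cell has codimension $d+1$. We call $X$ \emph{$k$-regular}, or of \emph{upper degree} $k$, if every $(d-1)$-cell lies in exactly $k$ of the $d$-cells. It has \emph{degree at most $\Delta$} if every vertex lies in at most $\Delta$ of the $d$-cells, and a family has \emph{bounded degree} if one $\Delta$ serves all its members. For a cell $\rho$ of codimension at least $2$, let $\Spec_0(\rho)$ be the non-trivial spectrum of the random walk on the $1$-skeleton of the link of $\rho$ (see Section \ref{sec:prelim}), and let $\lam(\rho)$ be the largest absolute value of an element of $\Spec_0(\rho)$. Following \cite{DK17}, $X$ is a \emph{two-sided $\lam$-expander} if $\lam(\rho)\leq\lam$ for every such $\rho$, including $\rho=\emptyset$.

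In a $k$-regular complex, the link of a cell of codimension $2$ is a $k$-regular graph. The natural question is therefore the following: \emph{how small can the upper degree be in an infinite, bounded degree family of two-sided $\lam$-expanders, and can $\lam$ approach the Ramanujan value $2\sqrt{k-1}/k$?}

The constructions known to us fall into two groups. The first consists of the algebraic ones, notably the Ramanujan complexes of \cite{LSV05} and the coset complexes of Kaufman and Oppenheim \cite{KO23}. They have bounded degree and excellent one-sided expansion, but their links in codimension $2$ are bipartite, so $\lam(\rho)=1$. Two-sided expanders are extracted from them by taking the $d$-skeleton of a complex of dimension at least $1/\lam$, as in \cite{DK17}, and Friedgut and Iluz \cite{FI20} showed how to make such complexes regular. For fixed $d$, the resulting upper degree is at least exponential in $1/\lam$.

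In the second group the upper degree is small, but the vertex degrees tend to infinity. Random Steiner complexes \cite{LLR19} have a complete $(d-1)$-skeleton, and Friedman's estimates apply to all their links simultaneously when $k$ is large in terms of $d$. The local lifts of Ben Yaacov, Dikstein and Maor \cite{BDM24}, which build on the $2$-lifts of Bilu and Linial \cite{BL06}, keep the upper degree of a given regular expander. Their guarantee for $\lam$ exceeds $1/\sqrt{k}$ by a factor polylogarithmic in $k$.

Our main result shows that bounded degree, two-sided expansion and the near-Ramanujan bound are compatible, with no restriction on $d$ or $k$.

\begin{theorem}\label{thm:main}
Let $d\geq 2$, $k\geq 3$ and $0<\eps\leq 1/k$. There is an infinite, bounded degree family of $k$-regular $d$-complexes with the following properties.
\begin{enumerate}[(1)]
\item The link of every cell of codimension $2$ is a $k$-regular graph with at least $1/\eps$ vertices, whose non-trivial eigenvalues have absolute value at most $2\sqrt{k-1}+\eps$.
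\item For every cell $\rho$ of codimension $j\geq 3$,
\[
\Spec_0(\rho)\subseteq\Big\{-\frac{1}{k+j-2}\Big\}\cup[-\eps,\eps].
\]
\end{enumerate}
In particular, these complexes are two-sided $\frac{2\sqrt{k-1}+\eps}{k}$-expanders.
\end{theorem}

By the Alon--Boppana bound, the constant $2\sqrt{k-1}$ in (1) cannot be lowered. Small links can do better than large ones, but in an infinite family they improve the upper degree by at most a factor depending on $d$:

\begin{corollary}\label{cor:least}
For $d\geq 2$ and $0<\lam<1$, let $k_d(\lam)$ be the least $k$ for which there is an infinite, bounded degree family of $k$-regular two-sided $\lam$-expanders of dimension $d$. Then
\[
\frac{1}{d\lam^2}\leq k_d(\lam)\leq\Big\lceil\frac{4}{\lam^2}\Big\rceil .
\]
\end{corollary}

Theorem \ref{thm:main} is deduced from a general statement, which does for the upper degree of a complex what the zig-zag product \cite{RVW02} does for the degree of a graph.

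\begin{theorem}[Degree reduction]\label{thm:reduction}
For all $d\geq 2$, $k\geq 3$, $\Delta\in\BN$ and $\eps>0$ there is a constant $C$ with the following property. Let $Y$ be a regular $d$-complex of degree at most $\Delta$ in which $\lam(\rho)\leq 1/\sqrt{k-1}$ for every cell $\rho$ of codimension $2$. Then there are a $k$-regular $d$-complex $X$ of degree at most $C$, with $|X^0|\leq C|Y^0|$, and a surjective, dimension preserving simplicial map $p:X\to Y$, such that:
\begin{enumerate}[(1)]
\item $X$ satisfies part (1) of Theorem \ref{thm:main}.
\item If $\rho\in X$ has codimension $j\geq 3$, then every element of $\Spec_0(\rho)$ either equals $-1/(k+j-2)$ or has absolute value at most $\max\{\eps,\lam(p(\rho))\}$.
\end{enumerate}
\end{theorem}

Let us outline the proof. We glue $d$-cells along their facets according to random permutations, in a variant of the permutation model for multicomplexes of Lubotzky, Luria and Rosenthal \cite{LLR18}. The result has only boundedly many links, so all of them are near-Ramanujan at once, even for $k=3$. It is not a simplicial complex, since many $(d-1)$-cells have the same vertices. We separate these cells by giving them random labels and requiring that the label can be read from data stored at the vertices. In the same step we attach to each $d$-cell a random Steiner system inside $Y$. The links in codimension $2$ then become lifts of the original links, with independent but biased permutations on the edges. Such a lift fails to be near-Ramanujan with a probability which is smaller than any power of its size, and this allows a union bound over all the links.

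Section \ref{sec:prelim} collects definitions and quoted results. In Section \ref{sec:resolved} we prepare the complex $Y$, in Section \ref{sec:construction} we construct $X$, and in Section \ref{sec:links} we analyse its links and prove the two theorems. Section \ref{sec:further} contains the proof of Corollary \ref{cor:least} and an application to the Laplacian. The estimate for biased lifts concerns graphs only and is proved in Appendix \ref{sec:appendix}.

The method has two limitations. It does not give links which are exactly Ramanujan. Also, it optimizes the upper degree only: the bound on the vertex degrees is large, and it relies on the algebraic complexes of \cite{KO23} as an input.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\ldots,n\}$ and $\ls n\rs=\{0,\ldots,n\}$. An \emph{ordered $j$-cell} is a sequence of $j+1$ distinct vertices which form a cell. For a cell $\rho$ and a vertex $u\notin\rho$ we abbreviate $\rho\cup\{u\}$ to $\rho u$.

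Let $\rho$ be a cell of positive codimension in a $d$-complex, and let $\tau$ be a uniformly random $d$-cell containing $\rho$. We denote by $\mu_\rho$ the law of a uniformly random vertex of $\tau\setminus\rho$. If the codimension is at least $2$, a \emph{random edge of the link} is a uniformly random ordered pair $(u,v)$ of distinct vertices of $\tau\setminus\rho$. The \emph{walk operator} $W_\rho$ on $L^2(\mu_\rho)$ is given by
\begin{equation}\label{eq:walk}
W_\rho f(v)=\BE[f(u)\mid v]=\sum_u\mu_{\rho v}(u)f(u).
\end{equation}
It is self-adjoint, and $\Spec_0(\rho)$ is its spectrum on the functions of mean zero. In a $k$-regular complex, and for $\rho$ of codimension $2$, the operator $kW_\rho$ is the adjacency operator of the link.

\begin{remark}\label{rem:skeleton}
Suppose that the complex is regular and that $\rho$ has codimension at least $3$. Deleting a uniformly random vertex of $\tau\setminus\rho$ from $\tau$ gives a uniformly random $(d-1)$-cell containing $\rho$. Hence a random edge of the link may be sampled from such a $(d-1)$-cell instead of from $\tau$.
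\end{remark}

A \emph{lift} of a graph $\Gamma$ is obtained by replacing every vertex $a$ by a finite set $\Phi_a$, its fiber, and every edge $\{a,b\}$ by the matching given by a bijection $\Phi_a\to\Phi_b$. The spectrum of the lift consists of the spectrum of $\Gamma$ and of the \emph{new} eigenvalues, which are those on the functions summing to zero on each fiber. In a \emph{uniformly random $n$-lift} all fibers are $[n]$ and the bijections are independent and uniform. A graph is \emph{$\ell$-sparse} if the subgraph induced on each ball of radius $\ell$ contains at most one cycle.

We rely on the following two results.

\begin{theorem}[Bordenave \cite{Bor20}, see also \cite{BC19}]\label{thm:bordenave}
Fix a finite connected $k$-regular graph, where $k\geq 3$, and $\eps>0$. With probability tending to $1$ as $n\to\infty$, all new eigenvalues of its uniformly random $n$-lift have absolute value at most $2\sqrt{k-1}+\eps$.
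\end{theorem}

\begin{theorem}[Kaufman--Oppenheim \cite{KO23}]\label{thm:KO}
For every $D\geq 2$ and $\eta>0$ there is an infinite, bounded degree family of $(D+1)$-partite $D$-complexes such that, in each of them, the automorphisms preserving the parts act transitively on the $D$-cells, and $\Spec_0(\rho)\subseteq[-1,\eta]$ for every cell $\rho$ of codimension at least $2$.
\end{theorem}

\section{Resolved complexes}\label{sec:resolved}

In this section we show that regular two-sided expanders exist, with some large upper degree, and that after a blow-up their ordered $d$-cells split into Steiner systems.

\subsection{Regular two-sided expanders}

The next proposition combines the passage to a skeleton from \cite{DK17} with the symmetrization of \cite{FI20}. We include the proof for completeness.

\begin{proposition}\label{prop:input}
For every $d\geq 2$ and $0<\delta<1$ there is an infinite, bounded degree family of regular $d$-complexes which are two-sided $\delta$-expanders.
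\end{proposition}

\begin{proof}
Fix $D\geq d+1/\delta$ and $\eta=\delta/D$. Let $P$ be a complex as in Theorem \ref{thm:KO}, with parts indexed by $\ls D\rs$, and let $\xi=(\xi_0,\ldots,\xi_D)$ be a uniformly random $D$-cell of $P$. By transitivity, for $I\subseteq\ls D\rs$ the tuple $\xi_I=(\xi_a)_{a\in I}$ is uniform on its set of values. Denote the size of this set by $n_I$.

Condition on $\xi_J=\rho$, where $m=D+1-|J|\geq 2$, and take distinct $a,b\notin J$. Let $f(\xi_a)$ and $g(\xi_b)$ have conditional mean $0$ and variance $1$. The function $F$ which equals $f$ on part $a$, equals $g$ on part $b$ and vanishes elsewhere has mean zero, and
\[
\langle F,F\rangle=\frac{2}{m},\qquad \langle W_\rho F,F\rangle=\frac{2\,\BE[f(\xi_a)g(\xi_b)]}{m(m-1)}.
\]
Thus $\BE[f(\xi_a)g(\xi_b)]\leq(m-1)\eta\leq\delta$. In other words, the conditional expectation operator between parts $a$ and $b$ has norm at most $\delta$ on the functions of mean zero.

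Now take independent copies $\xi^\gamma$ of $\xi$, one for each permutation $\gamma$ of $\ls D\rs$, and put $\zeta_a=\big(a,(\xi^\gamma_{\gamma(a)})_\gamma\big)$. Let $Y$ be the $d$-complex whose cells are the possible values of the sets $\zeta_I=\{\zeta_a:a\in I\}$ with $|I|\leq d+1$. Each $\zeta_I$ is uniform on a set of size $\prod_\gamma n_{\gamma(I)}$, and this number depends only on $|I|$. Call it $N_{|I|}$. For $J\subseteq I$, every value of $\zeta_J$ then extends to exactly $N_{|I|}/N_{|J|}$ values of $\zeta_I$. Hence $Y$ is regular, of upper degree $(D+1-d)N_{d+1}/N_d$. Its degree is bounded in terms of $D$ and the degree of $P$, and it has at least as many vertices as $P$.

Let $\rho$ be a value of $\zeta_J$ with $|J|\leq d-1$. A random edge of its link is obtained by choosing distinct $a,b\notin J$ uniformly, and then sampling $(\zeta_a,\zeta_b)$ given $\zeta_J=\rho$. On the functions which depend only on the index $a$, the operator $W_\rho$ is the walk on a complete graph, with non-trivial eigenvalue $-1/(D-|J|)\geq-\delta$. The conditional expectation operator between $\zeta_a$ and $\zeta_b$ is a tensor product, over $\gamma$, of the operators considered above, so it also has norm at most $\delta$ on the functions of mean zero. Therefore $W_\rho$ has norm at most $\delta$ on the functions which have mean zero on each part, and $\lam(\rho)\leq\delta$.
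\end{proof}

\subsection{Resolutions}

\begin{definition}
A \emph{resolution} of a $d$-complex $Y$ is a map $c$ from the ordered $d$-cells of $Y$ to a finite set of colors $\CC$ with the following property. For every $j\in\ls d\rs$, every ordered $(d-1)$-cell $(y_i)_{i\in\ls d\rs\setminus\{j\}}$ and every $\kappa\in\CC$, there is exactly one vertex $y_j$ such that $(y_0,\ldots,y_d)$ is an ordered $d$-cell of color $\kappa$. A complex together with a resolution is called \emph{resolved}.
\end{definition}

A resolved complex is $|\CC|$-regular. Conversely, given a $q$-regular $d$-complex $Y$, let $Y^+$ be the complex on $Y^0\times(\BZ/q\BZ)^d$ whose cells are the sets that project injectively onto cells of $Y$.

\begin{lemma}\label{lem:resolution}
The complex $Y^+$ has a resolution with $q^{d+1}$ colors. Its degree is at most $q^{d^2}$ times that of $Y$, and the projection $Y^+\to Y$ preserves $\lam(\rho)$ for every cell $\rho$ of codimension at least $2$.
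\end{lemma}

\begin{proof}
The bound on the degree is clear. A walk operator of $Y^+$ is the tensor product of the corresponding operator of $Y$ with averaging over $(\BZ/q\BZ)^d$, which only adds the eigenvalue $0$.

For every $(d-1)$-cell of $Y$, number the $q$ vertices of its link by $\BZ/q\BZ$. Let $((y_i,z_i))_{i\in\ls d\rs}$ be an ordered $d$-cell of $Y^+$. Index the $d$ coordinates of $z_i$ by $\ls d\rs\setminus\{i\}$ in increasing order, and let $\nu_j$ be the number of $y_j$ in the link of $\{y_i:i\neq j\}$. Give the ordered cell the color $(\kappa_0,\ldots,\kappa_d)$, where
\[
\kappa_j=\nu_j+\sum_{i\neq j}z_{i,j}.
\]
Suppose that the color and all entries other than the $j$-th are prescribed. The $j$-th equation does not involve $z_j$, and it determines $\nu_j$, hence $y_j$, hence all the $\nu_i$. For each $i\neq j$, the $i$-th equation then has a unique solution $z_{j,i}$.
\end{proof}

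\section{From permutations to simplicial complexes}\label{sec:construction}

Throughout this section and the next, $d\geq 2$, $k\geq 3$, $\eps>0$ and a set of colors $\CC$ are fixed, and $n$ is a large integer.

\subsection{The random multicomplex}

Let $K$ be the complete $d$-complex on $[k+d]$. It is $k$-regular, and its links in codimension $2$ are complete graphs on $k+1$ vertices. For every $\tau\in K^d$ and every $\si\in K^{d-1}$ contained in $\tau$, choose a permutation $\pi_{\tau,\si}$ of $[n]$. We call the elements of $K^d\times[n]$ \emph{chambers} and those of $K^{d-1}\times[n]$ \emph{panels}. The panels of the chamber $(\tau,\om)$ are the $d+1$ pairs $(\si,\pi_{\tau,\si}(\om))$ with $\si\subset\tau$. Every panel then belongs to $k$ chambers. This is the description of a regular multicomplex by permutations from \cite{LLR18}, except that the multicomplexes there are partite, whereas ours lies over $K$.

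For $\rho\in K^{d-2}$, let $\Gamma_\rho$ be the graph whose vertices are the panels $(\si,\om)$ with $\si\supset\rho$, and in which each chamber $(\tau,\om)$ with $\tau\supset\rho$ is an edge between its two such panels. Then $\Gamma_\rho$ is an $n$-lift of the complete graph on $[k+d]\setminus\rho$. In particular, it is simple and $k$-regular.

\begin{lemma}\label{lem:permutations}
Put $\ell=\lfloor\frac{1}{10}\log_k n\rfloor$. For all large $n$, the permutations can be chosen so that every $\Gamma_\rho$ is $\ell$-sparse and has all its non-trivial eigenvalues at most $2\sqrt{k-1}+\eps$ in absolute value.
\end{lemma}

\begin{proof}
Choose the permutations independently and uniformly. Each $\Gamma_\rho$ is then a uniformly random $n$-lift. The number of cells $\rho$ does not depend on $n$, so it suffices to show that one such lift has both properties with probability $1-o(1)$. The non-trivial eigenvalues of a complete graph equal $-1$, so the spectral bound follows from Theorem \ref{thm:bordenave}.

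Fix a vertex and expose, one at a time and in breadth-first order, the edges at the vertices within distance $\ell$ from it. There are at most $T=k^{\ell+2}=O(n^{1/10})$ exposures. Given the past, each of them ends at a vertex that was already seen with probability at most $(T+1)/(n-T)$. If the ball contains two cycles, this happens at least twice, which has probability $O(T^4/n^2)=O(n^{-8/5})$. A union bound over the $(k+1)n$ vertices completes the proof.
\end{proof}

From now on we fix permutations as in Lemma \ref{lem:permutations}.

\subsection{Labels and colors}

Let $\BF$ be a field of characteristic $2$ with $n^3\leq|\BF|<2n^3$, and fix distinct elements $t_\si\in\BF$ for $\si\in K^{d-1}$. Choose, independently and uniformly at random,
\begin{itemize}
\item a \emph{label} $\varphi(\si,\om)\in\BF$ for every panel,
\item a \emph{color} $\kappa(\tau,\om)\in\CC$ for every chamber.
\end{itemize}
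Write $S_\si=\{\varphi(\si,\om):\om\in[n]\}$.

\begin{claim}\label{clm:labels}
With probability $1-o(1)$, the following hold for every $\si\in K^{d-1}$.
\begin{enumerate}[(a)]
\item The labels $\varphi(\si,1),\ldots,\varphi(\si,n)$ are distinct.
\item $\big|\frac1n\sum_{\om}\psi(\varphi(\si,\om))\big|\leq\eps$ for every non-trivial additive character $\psi$ of $\BF$.
\end{enumerate}
\end{claim}

\begin{proof}
For a given $\si$, part (a) fails with probability at most $n^2/|\BF|\leq 1/n$. The numbers $\psi(\varphi(\si,\om))$ are independent uniform signs, so by Hoeffding's inequality part (b) fails with probability at most $2|\BF|e^{-\eps^2n/2}$. (This is the abelian case of the argument of \cite{AR94}.)
\end{proof}

\subsection{The complex $X(Y)$}

Let $\CP$ be the space of polynomials over $\BF$ of degree less than $d$. For $\si\in K^{d-1}$ and a family $x=(x_v)$ of elements of $\CP$, indexed by a set containing $\si$, put
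\[
h_\si(x)=\sum_{v\in\si}x_v(t_\si).
\]
Let $Y$ be a resolved $d$-complex with color set $\CC$. For $\rho\in K$, $x\in\CP^\rho$ and $y\in(Y^0)^\rho$ we write
\[
[\rho,x,y]=\{(v,x_v,y_v):v\in\rho\}\subseteq[k+d]\times\CP\times Y^0,
\]
and we regard $y$ as a sequence by listing the elements of $\rho$ in increasing order.

\begin{definition}\label{def:X}
$X(Y)$ is the $d$-complex whose $d$-cells are the sets $[\tau,x,y]$, with $\tau\in K^d$, for which there is $\om\in[n]$ such that
\begin{align}
&h_\si(x)=\varphi(\si,\pi_{\tau,\si}(\om))\quad\text{for every $(d-1)$-cell }\si\subset\tau,\label{eq:label}\\
&y\text{ is an ordered $d$-cell of $Y$ of color }\kappa(\tau,\om).\label{eq:color}
\end{align}
\end{definition}

\begin{proposition}\label{prop:structure}
Assume Claim \ref{clm:labels}(a).
\begin{enumerate}[(1)]
\item The $(d-1)$-cells of $X(Y)$ are the sets $[\si,x,y]$ in which $\si\in K^{d-1}$, $h_\si(x)\in S_\si$, and $y$ is an ordered $(d-1)$-cell of $Y$.
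\item $X(Y)$ is $k$-regular.
\item The cells of dimension at most $d-2$ are the sets $[\rho,x,y]$ in which $|\rho|\leq d-1$, $x$ is arbitrary, and $y$ is an ordered cell of $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every $(d-1)$-cell has the form stated in (1). Conversely, let $[\si,x,y]$ have this form, let $u$ be one of the $k$ elements of $[k+d]\setminus\si$, and put $\tau=\si u$. Since the labels are distinct, equation \eqref{eq:label} for $\si$ holds for exactly one $\om$. Each of the other $d$ facets $\si'$ of $\tau$ contains $u$, and its equation prescribes the value $x_u(t_{\si'})$. The $d$ points $t_{\si'}$ are distinct, so these equations have exactly one solution $x_u\in\CP$. By the definition of a resolution, \eqref{eq:color} has exactly one solution $y_u$. Thus $[\si,x,y]$ lies in exactly one $d$-cell for each $u$, which proves (1) and (2).

For (3), extend $\rho$ to a cell $\si\in K^{d-1}$ and $y$ to an ordered $(d-1)$-cell of $Y$. As $\si\setminus\rho$ is not empty, $x$ can be extended so that $h_\si(x)$ takes any given value, and (1) applies.
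\end{proof}

In particular, the vertex set of $X(Y)$ is $[k+d]\times\CP\times Y^0$, and the projection to the last coordinate is a surjective, dimension preserving simplicial map $p:X(Y)\to Y$. If $Y$ has degree at most $\Delta$, then the degree of $X(Y)$ is at most
\begin{equation}\label{eq:degree}
\big((k+d)|\CP|\big)^d\Delta .
\end{equation}

\section{The links of $X(Y)$}\label{sec:links}

\subsection{Codimension at least three}

\begin{proposition}\label{prop:low}
Assume both parts of Claim \ref{clm:labels}, and let $\widehat\rho=[\rho,x,y]$ be a cell of $X(Y)$ of codimension $j\geq 3$. Then every element of $\Spec_0(\widehat\rho)$ either equals $-1/(k+j-2)$ or has absolute value at most $\max\{\eps,\lam(p(\widehat\rho))\}$.
\end{proposition}

\begin{proof}
Both $X(Y)$ and $Y$ are regular, so Remark \ref{rem:skeleton} applies to each of them. By Proposition \ref{prop:structure}(1), a uniformly random $(d-1)$-cell containing $\widehat\rho$ is obtained as follows: choose $\si\supset\rho$ uniformly, extend $x$ uniformly subject to $h_\si(x)\in S_\si$, and independently extend $y$ uniformly to an ordered $(d-1)$-cell. Indeed, the number of extensions is the same for every $\si$, because $|S_\si|=n$.

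Hence a random edge $((u,x_u,y_u),(v,x_v,y_v))$ of the link has the following law. The pair $(u,v)$ is a uniformly random ordered pair of distinct elements of $[k+d]\setminus\rho$, which is a set of size $k+j-1$. The pair $(y_u,y_v)$ is a random edge of the link of $p(\widehat\rho)$, independent of everything else. Given $(u,v)$, the polynomial $x_u$ is uniform and $x_v=x_u+z$, where $z$ is independent of $x_u$ and
\begin{itemize}
\item if $j\geq 4$, then $z$ is uniform in $\CP$, since $\si$ has a further vertex outside $\rho uv$;
\item if $j=3$, then $\si=\rho uv$, and $z$ is uniform subject to $z(t_\si)\in S_\si+\sum_{w\in\rho}x_w(t_\si)$.
\end{itemize}
In both cases $|\BE\,\chi(z)|\leq\eps$ for every non-trivial additive character $\chi$ of $\CP$. In the second case this expectation vanishes unless $\chi$ factors through evaluation at $t_\si$, and then Claim \ref{clm:labels}(b) applies. So the operator $Q_{uv}$ of convolution by the law of $z$ fixes the constants and has norm at most $\eps$ on their orthogonal complement.

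Writing $E_{uv}$ for the matrix units, we have shown that
\[
W_{\widehat\rho}=\frac{1}{k+j-2}\sum_{u\neq v}E_{uv}\otimes Q_{uv}\otimes W_{p(\widehat\rho)}.
\]
On the functions which have mean zero in the $\CP$-coordinate, its norm is at most $\eps$. On the functions which do not depend on that coordinate, it is the tensor product of $W_{p(\widehat\rho)}$ with the walk on a complete graph with $k+j-1$ vertices. The eigenvalues of the latter are $1$ and $-1/(k+j-2)$, and the statement follows.
\end{proof}

\subsection{Codimension two}

Here we use the following estimate, which is proved in Appendix \ref{sec:appendix}. In a lift with fibers $\Phi_a$, let $H_a$ be the space of real functions on $\Phi_a$ with sum zero. The bijection attached to an edge $\{a,b\}$ induces an isometry $U_{ab}:H_b\to H_a$, and $U_{ba}=U_{ab}^{-1}=U_{ab}^*$.

\begin{proposition}[Biased lifts]\label{prop:lifts}
For every $k\geq 3$ and $\eps>0$ there are $\beta>0$ and $\ell_0$ with the following property. Let $\Gamma$ be an $\ell$-sparse, simple, $k$-regular graph on $N$ vertices, where $\ell\geq\ell_0$. Consider a random lift of $\Gamma$ with fibers of size $M$, in which the bijections of different edges are independent and
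\[
\|\BE\,U_{ab}\|\leq\frac{1}{\sqrt{k-1}}\qquad\text{for every edge }\{a,b\}.
\]
Then the probability that some new eigenvalue exceeds $2\sqrt{k-1}+\eps$ in absolute value is at most $NMe^{-\beta\ell^2}$.
\end{proposition}

\begin{proposition}\label{prop:top}
Fix $\Delta\in\BN$. With probability $1-o(1)$ as $n\to\infty$, the following holds simultaneously for all resolved $d$-complexes $Y$ with color set $\CC$ and degree at most $\Delta$, in which $\lam(\cdot)\leq 1/\sqrt{k-1}$ on all cells of codimension $2$: every link of codimension $2$ in $X(Y)$ has at least $n$ vertices, and its non-trivial eigenvalues have absolute value at most $2\sqrt{k-1}+\eps$.
\end{proposition}

\begin{proof}
Fix $\rho\in K^{d-2}$, $x\in\CP^\rho$ and an ordered $(d-2)$-cell $y$ of $Y$. Let $B$ be the vertex set of the link of $y$, so that $|B|\leq 2\Delta$. We first define a lift of $\Gamma_\rho$, for every outcome of the labels and colors. The fiber over the panel $a=(\rho u,\om')$ is $\Phi_a=\CP_a\times B$, where
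\[
\CP_a=\Big\{x_u\in\CP:\ x_u(t_{\rho u})+\sum_{w\in\rho}x_w(t_{\rho u})=\varphi(a)\Big\}.
\]
Let $(\tau,\om)$ be an edge of $\Gamma_\rho$, with $\tau=\rho uv$, and let $a$ and $b$ be its endpoints over $\rho u$ and $\rho v$. We match $(x_u,y_u)\in\Phi_a$ with $(x_v,y_v)\in\Phi_b$ if the extended families $x$ and $y$ satisfy \eqref{eq:label} and \eqref{eq:color} for this $\om$. The equations \eqref{eq:label} for $\rho u$ and $\rho v$ hold by the definition of the fibers. The remaining $d-1$ equations read
\begin{equation}\label{eq:voltage}
x_v(t_\si)=x_u(t_\si)+\sum_{w\in\si\cap\rho}x_w(t_\si)+\varphi(\si,\pi_{\tau,\si}(\om)),
\end{equation}
where $\si$ ranges over the facets of $\tau$ which do not contain $\rho$. Interpolation and the definition of a resolution show that this matching is a bijection $\Phi_a\to\Phi_b$. When the labels are distinct, Definition \ref{def:X} and Proposition \ref{prop:structure}(1) show that the lift is exactly the link of $[\rho,x,y]$ in $X(Y)$.

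Next we verify the hypotheses of Proposition \ref{prop:lifts}. Condition on the labels of all panels $(\si,\om')$ with $\si\supset\rho$. This fixes the fibers, each of which has size $|\BF|^{d-1}|B|$. The bijection of the edge $(\tau,\om)$ now depends only on $\kappa(\tau,\om)$ and on the $d-1$ labels in \eqref{eq:voltage}, and we have not conditioned on any of these. A panel $(\si,\om')$ with $\si\not\supset\rho$ occurs in \eqref{eq:voltage} for at most one edge, because necessarily $\tau=\si\cup\rho$ and $\om=\pi_{\tau,\si}^{-1}(\om')$. Hence the bijections are independent.

For a fixed $(x_u,y_u)\in\Phi_a$, the $d-1$ values in \eqref{eq:voltage} are independent and uniform, so $x_v$ is uniform in $\CP_b$. Since $\kappa(\tau,\om)$ is uniform, $y_v$ is a uniformly random neighbor of $y_u$ in the link of $y$, and it is independent of $x_v$. Thus $\BE\,U_{ab}$ averages a function over $\CP_b$ and then applies $W_y$. The link of $y$ is a regular graph, so
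\[
\|\BE\,U_{ab}\|\leq\lam(y)\leq 1/\sqrt{k-1}.
\]
By Lemma \ref{lem:permutations} and Proposition \ref{prop:lifts}, the lift has a non-trivial eigenvalue of absolute value greater than $2\sqrt{k-1}+\eps$ with probability at most
\begin{equation}\label{eq:failure}
(k+1)n\cdot 2\Delta|\BF|^{d-1}\cdot e^{-\beta\ell^2}=e^{-\Omega(\log^2n)}.
\end{equation}

It remains to take a union bound. There are $O(1)$ choices of $\rho$ and $|\BF|^{d(d-1)}=n^{O(1)}$ choices of $x$. The lift depends on $(Y,y)$ only through the set $B$ and the permutations of $B$ which the resolution assigns to each color and each pair of positions in $\ls d\rs$. Up to renaming the elements of $B$, the number of such data is bounded in terms of $d$, $|\CC|$ and $\Delta$. So only $n^{O(1)}$ random lifts occur, for all the complexes $Y$ together. The statement now follows from \eqref{eq:failure} and Claim \ref{clm:labels}(a).
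\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
The upper degree $q$ of $Y$ is at most $\Delta$, so we may treat each value of $q$ separately. By Lemma \ref{lem:resolution}, the complex $Y^+$ is resolved by $q^{d+1}$ colors, has degree at most $q^{d^2}\Delta$, and has the same values of $\lam(\cdot)$ as $Y$. Choose $n\geq 1/\eps$ so large that some choice of labels and colors satisfies both Claim \ref{clm:labels} and Proposition \ref{prop:top}, the latter with $q^{d^2}\Delta$ in place of $\Delta$. This choice does not depend on $Y$.

Put $X=X(Y^+)$, and let $p$ be the composition of the projections $X\to Y^+\to Y$. By Proposition \ref{prop:structure} and \eqref{eq:degree}, the complex $X$ is $k$-regular, it has $(k+d)|\CP|q^d|Y^0|$ vertices, and its degree is bounded independently of $Y$. Parts (1) and (2) are Propositions \ref{prop:top} and \ref{prop:low}.
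\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the family given by Proposition \ref{prop:input} for $\delta=\eps$. Since $\eps\leq 1/k\leq 1/\sqrt{k-1}$, Theorem \ref{thm:reduction} applies to all its members with a single constant $C$. The resulting complexes map onto arbitrarily large complexes, so there are infinitely many of them.
\end{proof}

\begin{remark}
The permutations, labels and colors form one finite object which serves the whole family. Once it is fixed, $X$ is obtained from $Y$ by a deterministic local rule. The complexes of Theorem \ref{thm:main} are therefore as explicit as those of \cite{KO23}.
\end{remark}

\section{Further consequences}\label{sec:further}

\subsection{The least upper degree}

\begin{proposition}\label{prop:lower}
If $X$ is a $k$-regular two-sided $\lam$-expander of dimension $d$ and degree at most $\Delta$, then
\[
d\lam^2\geq\frac1k-\frac{\Delta}{|X^0|}.
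\]
\end{proposition}

\begin{proof}
For a cell $\rho$ of positive codimension put $s(\rho)=\sum_u\mu_\rho(u)^2$. Let $\rho$ have codimension at least $2$, and let $f$ be the indicator of a vertex $u$ of its link. By \eqref{eq:walk}, $W_\rho f(v)=\mu_{\rho v}(u)$. The variance of $W_\rho f$ is at most $\lam^2$ times the variance of $f$, and so
\[
\BE_{v\sim\mu_\rho}\big[\mu_{\rho v}(u)^2\big]-\mu_\rho(u)^2\leq\lam^2\mu_\rho(u).
\]
Summing over $u$, we find a vertex $v$ with $s(\rho v)\leq s(\rho)+\lam^2$. Starting from the empty cell and repeating this $d$ times, we reach a $(d-1)$-cell $\si$ with
\[
\frac1k=s(\si)\leq s(\emptyset)+d\lam^2.
\]
Finally, $s(\emptyset)\leq\max_u\mu_\emptyset(u)\leq\Delta/((d+1)|X^d|)\leq\Delta/|X^0|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:least}]
The lower bound follows from Proposition \ref{prop:lower} by letting $|X^0|\to\infty$. For $k=\lceil 4/\lam^2\rceil$ we have $k\geq 3$ and $2\sqrt{k-1}/k<2/\sqrt{k}\leq\lam$, so the upper bound follows from Theorem \ref{thm:main} with $\eps$ small enough.
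\end{proof}

\subsection{The upper Laplacian}

Let $\delta_{d-1}$ be the coboundary operator on real $(d-1)$-cochains, let $\Delta^+=\delta_{d-1}^*\delta_{d-1}$, where the adjoint refers to the standard inner products, and let $B^{d-1}$ be the space of coboundaries. Garland's method \cite{Gar73} turns Theorem \ref{thm:main} into a two-sided estimate for $\Delta^+$.

\begin{corollary}
For every complex $X$ of Theorem \ref{thm:main}, the spectrum of $\Delta^+$ on $(B^{d-1})^\perp$ lies within distance $d(2\sqrt{k-1}+\eps)$ of $k$. In particular, $H^{d-1}(X;\BR)=0$ if $k\geq 4d^2$ and $\eps$ is small enough.
\end{corollary}

\begin{proof}
Orient each $(d-2)$-cell $\rho$, let $A_\rho$ be the adjacency operator of its link, and for a cochain $f$ put $f_\rho(u)=f(u,\rho)$. Two facets of a $d$-cell meet in exactly one $(d-2)$-cell. Expanding $\|\delta_{d-1}f\|^2$ therefore gives
\[
\langle\Delta^+f,f\rangle=k\|f\|^2-\sum_\rho\langle A_\rho f_\rho,f_\rho\rangle,
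\qquad\text{and moreover}\qquad
\sum_\rho\|f_\rho\|^2=d\|f\|^2.
\]
If $f\perp B^{d-1}$, then every $f_\rho$ sums to zero, and Theorem \ref{thm:main}(1) bounds each term of the first sum. For the last statement, note that $k>2d\sqrt{k-1}$ when $k\geq 4d^2$.
\end{proof}

\appendix

\section{Biased lifts of regular graphs}\label{sec:appendix}

In this appendix we prove Proposition \ref{prop:lifts}. For uniformly random $2$-lifts, where $\BE\,U_{ab}=0$, an estimate of this kind is due to Mohanty, O'Donnell and Paredes \cite{MOP22}. As in their work and in \cite{Fri08,Bor20}, we count non-backtracking walks in a graph with few short cycles. The additional point is that a walk may now use an edge only once. The bound on the bias pays exactly for the extra freedom of such walks.

\begin{lemma}\label{lem:two_paths}
In an $\ell$-sparse graph there are at most two non-backtracking walks with given endpoints and a given length $i\leq\ell$.
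\end{lemma}

\begin{proof}
Such walks stay in the ball of radius $\ell$ around their initial vertex $a$. If the ball is a tree, the claim is clear. Otherwise, its universal cover is a line with finite trees attached, and the deck group translates this line. The walks from $a$ to $b$ correspond to the lifts of $b$ at distance $i$ from a fixed lift of $a$. All lifts of $b$ have the same distance from the line, and they have distinct projections to it. The distance from the lift of $a$ to a lift of $b$ is strictly increasing in the distance between their projections, so each value is attained at most twice.
\end{proof}

Put $L=2\ell^2$. A \emph{tour} is a walk of length $L$ which is a concatenation of $2\ell$ non-backtracking walks of length $\ell$, called its \emph{legs}. Let $e(w)$ be the number of distinct edges of a tour $w$.

\begin{lemma}\label{lem:tours}
In an $\ell$-sparse, simple, $k$-regular graph on $N$ vertices,
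\[
\sum_w(k-1)^{-e(w)}\leq NR^{2\ell},\qquad\text{where }R=16(\ell+1)^4(L+1)
\]
and the sum is over all tours.
\end{lemma}

\begin{proof}
Let $a_0,\ldots,a_\ell$ be a leg, and let $O$ be the set of vertices which the tour visits up to and including the start of this leg. Let $i$ be the last index with $a_i\in O$. Let $j$ be the largest index such that $a_i,\ldots,a_j$ are distinct, and let $j'$ be the last index with $a_{j'}\in\{a_i,\ldots,a_j\}$. We call the steps which arrive at
\begin{equation}\label{eq:free}
a_{i+1},\ldots,a_j,\ a_{j'+1},\ldots,a_\ell
\end{equation}
\emph{free}.

The vertices in \eqref{eq:free} lie outside $O$, and we claim that they are distinct. This is clear if $j=\ell$. If $j<\ell$, then $a_i,\ldots,a_{j+1}$ contains a cycle. The vertices $a_{j'+1},\ldots,a_\ell$ avoid $\{a_i,\ldots,a_j\}$, so a repetition among them would produce a second cycle in the ball of radius $\ell$ around $a_0$. This proves the claim. Consequently, the free steps of the whole tour arrive at distinct vertices, none of which is the initial one. A connected graph with $e(w)$ edges has at most $e(w)+1$ vertices, so the tour has at most $e(w)$ free steps.

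Given the preceding part of the tour, a leg is determined by the following data:
\begin{itemize}
\item the indices $i,j,j'$, with at most $(\ell+1)^3$ choices;
\item the vertex $a_i\in O$ and the walk from $a_0$ to it, with at most $2(L+1)$ choices by Lemma \ref{lem:two_paths};
\item the walk from $a_i$ to $a_j$, with at most $2(k-1)^{j-i}$ choices;
\item the vertex $a_{j'}\in\{a_i,\ldots,a_j\}$ and the walk from $a_j$ to it, with at most $2(\ell+1)$ choices by Lemma \ref{lem:two_paths};
\item the walk from $a_{j'}$ to $a_\ell$, with at most $2(k-1)^{\ell-j'}$ choices.
\end{itemize}
Hence, if a leg with $r$ free steps is given the weight $(k-1)^{-r}$, the possible next legs have total weight at most $R$. Multiplying over the $2\ell$ legs and summing over the initial vertex gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lifts}]
The new eigenvalues are those of the self-adjoint operator $A$ on $\bigoplus_aH_a$ with blocks $U_{ab}$. Since $\|A\|\leq k$, we may assume that $2\sqrt{k-1}+\eps<k$. Write
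\[
2\sqrt{k-1}+\eps=\theta+\frac{k-1}{\theta},\qquad\sqrt{k-1}<\theta<k-1.
\]
Define polynomials by $g_1(z)=z$, $g_2(z)=z^2-k$ and $g_{i+1}(z)=zg_i(z)-(k-1)g_{i-1}(z)$ for $i\geq 2$. Because $U_{ab}U_{ba}$ is the identity, induction shows that the $(a,b)$ block of $g_i(A)$ is the sum of the products $U_{a_0a_1}\cdots U_{a_{i-1}a_i}$ over the non-backtracking walks $a=a_0,\ldots,a_i=b$.

Let $2\sqrt{k-1}+\eps\leq z\leq k$. Then $z=\alpha+\alpha'$, where $\alpha\alpha'=k-1$, $\alpha\geq\theta$ and $\alpha'\geq 1$. We have
\[
g_2(z)-\alpha g_1(z)=\alpha'^2-1\geq 0,\qquad
g_{i+1}(z)-\alpha g_i(z)=\alpha'\big(g_i(z)-\alpha g_{i-1}(z)\big)\quad(i\geq 2).
\]
It follows that $g_\ell(z)\geq\alpha^{\ell-1}z\geq\theta^\ell$. As $g_\ell$ is either even or odd, Markov's inequality gives
\begin{equation}\label{eq:markov}
\BP\big(\|A\|>2\sqrt{k-1}+\eps\big)\leq\theta^{-L}\,\BE\,\tr\big(g_\ell(A)^{2\ell}\big).
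\end{equation}

The trace in \eqref{eq:markov} is the sum, over the closed tours $w$, of the trace of the product of the operators $U_{ab}$ along $w$. Suppose that exactly $s$ edges are traversed only once by $w$. Then $L\geq s+2(e(w)-s)$, that is, $s\geq 2e(w)-L$. By independence, averaging over the bijections of these $s$ edges replaces each of the corresponding factors by its expectation, and the other factors are isometries. The expected contribution of $w$ is therefore at most
\[
M(k-1)^{-s/2}\leq M(k-1)^{L/2-e(w)}
\]
in absolute value. By Lemma \ref{lem:tours}, the right-hand side of \eqref{eq:markov} is at most
\[
NM\,R^{2\ell}\Big(\frac{\sqrt{k-1}}{\theta}\Big)^{2\ell^2}.
\]
Since $R^{2\ell}=e^{O(\ell\log\ell)}$, this is at most $NMe^{-\beta\ell^2}$ for $\beta=\log(\theta/\sqrt{k-1})>0$ and all large $\ell$.
\end{proof}

\end{document}
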